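\documentclass[letterpaper,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\RR}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fE}{\mathfrak E}
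\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\bd}{\mathbf d}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\sa}{\mathsf a}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\sU}{\mathsf U}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\nv}{\mathrm{nv}}

\title{Virasoro operators for logarithmic Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

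\begin{abstract}
Guo, Wu and You constructed Virasoro operators for a smooth projective variety $X$ relative to a smooth divisor. We construct such operators for every simple normal crossings divisor $D$. They act on the logarithmic descendant potential in all genera and for all contact orders. They are obtained from the absolute operators, written for $T_X(-\log D)$, by adding a correction that depends only on $D$ and its normal data. They satisfy the Virasoro relations on the whole space of state-valued series. They annihilate the potential exactly when the absolute constraints hold in the curve classes that meet every component of $D$ nonnegatively. Neither statement assumes the Virasoro conjecture for any stratum of $D$. In particular, the logarithmic constraints hold for every simple normal crossings divisor in a smooth projective toric variety or rational surface.
\end{abstract}

\maketitle
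\tableofcontents

\section{Introduction}

\subsection{Absolute Gromov--Witten theory and Virasoro operators}

Let $X$ be a connected smooth complex projective variety of dimension $d$. Fix a basis $\phi_a\in H^{p_a,q_a}(X)$ of $H^*(X,\C)$ with $\phi_0=1$, and let $\phi^a$ be the left dual basis. Put $\bt(\psi)=\sum_m\bt_m\psi^m$, where $\bt_m=\sum_at_m^a\phi_a$. The disconnected descendant potential is
\[
 Z^X=\sum_{g,n,\beta}\frac{\hbar^{g-1}Q^\beta}{n!}
 \int_{[\Mbar^\bullet_{g,n}(X,\beta)]^{\vir}}\prod_{j=1}^n\ev_j^*\bt(\psi_j).
\]
Here the domain $C$ may be disconnected or empty, and $g=1-\chi(\cO_C)$. Koszul signs are understood throughout, and $\deg\beta$ is the degree for a fixed ample line bundle.

Write $\partial_{m,\gamma}$ for the derivative that inserts $\gamma\psi^m$, and set it to zero for $m<0$. Put $b_a=p_a+(1-d)/2$, $\rho=c_1(X)$ and $\widetilde t^a_m=t^a_m-\delta_{m,1}\delta_{a,0}$. Define $[x]^k_i$ by $\prod_{j=0}^k(y+x+j)=\sum_i[x]^k_iy^i$. For $k\ge-1$, the operators of Eguchi--Hori--Xiong and Katz \cite{EHX,Get} are
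\begin{equation}\label{eq:L}
\begin{aligned}
 L_k^X={}&\sum_{m,i,a}[m+b_a]^k_i\,\widetilde t_m^a\,\partial_{m+k-i,\rho^i\phi_a}
 +\frac1{2\hbar}\int_X\bt_0\,\rho^{k+1}\bt_0+\delta_{k,0}\,\varepsilon^X\\
 &+\frac\hbar2\sum_{i+m+m'=k-1}\sum_a(-1)^{m+1}[-m-b_a]^k_i\,
 \partial_{m,\phi_a}\partial_{m',\rho^i\phi^a},
\end{aligned}
\end{equation}
where $\varepsilon^X=\frac1{48}\int_X\bigl((3-d)c_d-2c_1c_{d-1}\bigr)$. They satisfy $[L_k^X,L_l^X]=(k-l)L_{k+l}^X$. The Virasoro conjecture for $X$, denoted $\Vir(X)$, states that $L_k^XZ^X=0$ for all $k\ge-1$.

The conjecture is known when the quantum cohomology is generically semisimple, by Givental \cite{Giv} and Teleman \cite{Tel}, and for curves, by Okounkov and Pandharipande \cite{OP}. A preprint of OpenAI \cite{OAI} treats complete intersections in projective space. Liu and Wang \cite{LW} have posted an AI-generated proof for every $X$, which they state they have not yet verified independently. Our proofs use neither of these two preprints.

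\subsection{Logarithmic Gromov--Witten theory}

Let $D=D_1+\dots+D_r$ be a nonempty simple normal crossings divisor in $X$, with irreducible components $D_i$. Write $D\cdot\beta=(D_i\cdot\beta)_i\in\ZZ^r$, and let $Z^X_{\bd}$ be the part of $Z^X$ with $D\cdot\beta=\bd$.

Put $\NN=\ZZ_{\ge0}$. A contact order is a nonzero vector $w\in\NN^r$. It determines the stratum $D_w=\bigcap_{w_i>0}D_i$. Fix a homogeneous basis of the cohomology of each nonempty stratum, containing $1$. A \emph{relative condition} is a multiset
\[
 \lambda=\bigl((w_1,\delta_1),\dots,(w_\ell,\delta_\ell)\bigr),\qquad
 |\lambda|=w_1+\dots+w_\ell\in\NN^r,
\]
where $w_h$ is a contact order, $\delta_h$ is a basis element of $H^*(D_{w_h})$, and no pair with odd $\delta_h$ is repeated. We fix an ordering of each $\lambda$. Only finitely many conditions have a given value of $|\lambda|$. For $\bd\in\NN^r$, the \emph{transverse} condition $\lambda_{\bd}$ consists of $d_i$ copies of $(e_i,1)$ for each $i$, where $e_i$ is the $i$th unit vector.

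Let $\Mbar^\bullet_{g,n}(X/D,\beta,\bw)$ be the space of possibly disconnected stable logarithmic maps \cite{AC,Chen,GS}, with $n$ ordinary markings and with labelled markings of contact orders $\bw=(w_h)$. Define
\[
 Z_\lambda=\sum_{g,n}\ \sum_{D\cdot\beta=|\lambda|}\frac{\hbar^{g-1}Q^\beta}{n!}
 \int_{[\Mbar^\bullet_{g,n}(X/D,\beta,\bw)]^{\vir}}
 \prod_{j=1}^n\ev_j^*\bt(\psi_j)\prod_{h=1}^\ell\ev_h^*\delta_h .
\]
Put $\KK=\C((\hbar))$, and let $\KK[[\bt]]$ be the ring of all formal $\KK$-linear combinations of monomials in the $t^a_m$. A \emph{state-valued series} is any family $\bF=(F_\lambda)_\lambda$ of series in the $Q^\beta$, with $\beta$ effective and with coefficients in $\KK[[\bt]]$. The logarithmic potential is the state-valued series $\bZ^{X/D}=(Z_\lambda)_\lambda$. For smooth $D$ it is the potential of Jun Li's relative theory \cite{AMW}.

\subsection{Relative Virasoro operators}

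Let $L_k^{X/D,\log}$ be given by \eqref{eq:L} with the Chern classes of $T_X(-\log D)$ in place of those of $T_X$, and let $\varepsilon^{X/D,\log}$ be the resulting constant. Both $L_k^X$ and $L_k^{X/D,\log}$ act on state-valued series entry by entry.

Pandharipande \cite{Pan} raised the problem of finding Virasoro constraints relative to a divisor. For curves, the operators $L_k^{X/D,\log}$ already annihilate the potential \cite{OP}. For a smooth divisor in any dimension, Guo, Wu and You \cite{GWY} added to $L_k^{X/D,\log}$ a matrix determined by $D$ and its normal bundle. Assuming $\Vir(D)$, they showed that the resulting constraints are equivalent to $\Vir(X)$, and that the Virasoro relations hold on the solutions of certain insertion equations. They also showed that the relations fail on the full space for $(\PP^2,\PP^1)$.

When the components of $D$ meet, Tseng and You \cite{TY} proved genus-zero constraints for a theory defined by root stacks. Its relation to the genus-zero logarithmic theory is described in \cite{BNR}. We know of no earlier result in higher genus for such divisors.

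\begin{ques}
Are there Virasoro operators for the logarithmic theory of every simple normal crossings pair, in all genera? Can they be made to satisfy the Virasoro relations identically, with no hypothesis on $D$?
\end{ques}

The answer to both parts is yes. We first describe the corrections that occur. Let $\nu:\widetilde D=\coprod_iD_i\to X$ be the natural map, and let $\bv$ be a descendant input on $\widetilde D$. It is always specialized to $\nu^*\bt$. The derivatives $\partial_{m,\nu_*\gamma}$ with $\gamma\in H^*(\widetilde D)$ are called \emph{boundary derivatives}. Let $\cN$ denote the line bundles $\cO_X(D_i)|_D$ together with their canonical sections. For smooth connected $D$, this is just the normal bundle.

\begin{defn}\label{def:boundary}
Consider matrices whose rows and columns are indexed by $\ZZ^r$-graded sets with finitely many elements in each degree. The relative conditions form such a set, and so does any subset of $\ZZ^r$. A \emph{boundary operator} is such a matrix whose $(\lambda,\lambda')$ entry has the form
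\[
 \sum_{\beta,M}Q^\beta\,\bv^M\,p_{\beta,M}.
\]
Here $\beta\in H_2(D,\ZZ)$ is effective with $D\cdot\beta=|\lambda|-|\lambda'|$, the factor $\bv^M$ is a monomial, and $p_{\beta,M}$ is a polynomial over $\KK$ in the boundary derivatives. A \emph{boundary matrix} is a boundary operator without derivatives. A formula is \emph{local} if a single expression, depending only on $(D,\cN)$, works for every $X$ with this boundary.
\end{defn}

Let $\Vir(X/D)$ denote the statement that the operators of the following theorem annihilate $\bZ^{X/D}$. By part (4), it does not depend on the choices made in constructing them.

\begin{thm}\label{thm:main}
Let $D$ be a simple normal crossings divisor in a smooth projective variety $X$. There are operators $L_k^{X/D}$, $k\ge-1$, with the following properties.
\begin{enumerate}
\item We have
\[
 L_k^{X/D}=L_k^{X/D,\log}+\Delta L_k,
\]
where $\Delta L_k$ is a local boundary operator and $\Delta L_{-1}=0$.

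\item On the space of all state-valued series,
\[
 [L_k^{X/D},L_l^{X/D}]=(k-l)L_{k+l}^{X/D}.
\]

\item There are local boundary matrices $P_{m,\gamma}$ and $\Delta_k$ such that $\bZ^{X/D}$ solves the insertion equations
\begin{equation}\label{eq:insertion}
 \partial_{m,\nu_*\gamma}\bF=P_{m,\gamma}(\nu^*\bt)\,\bF
 \qquad(m\ge0,\ \gamma\in H^*(\widetilde D)),
\end{equation}
and every solution satisfies $L_k^{X/D}\bF=\bigl(L_k^{X/D,\log}+\Delta_k(\nu^*\bt)\bigr)\bF$.

\item For each $k$,
\[
 L_k^{X/D}\bZ^{X/D}=0\quad\Longleftrightarrow\quad
 L_k^XZ^X_{\bd}=0\ \text{ for all }\bd\in\NN^r.
\]
In particular, $\Vir(X)$ implies $\Vir(X/D)$. The two are equivalent if each $D_i$ is nef or satisfies $\Vir(D_i)$.
\end{enumerate}
\end{thm}

\begin{rmk}
Part (3) gives constraints of the same shape as those of \cite{GWY}. For smooth connected $D$ satisfying $\Vir(D)$, our operators can be chosen to agree with theirs on their solution space (Remark~\ref{rmk:smooth}). The boundary derivatives in (1) cannot in general be avoided if (2) is to hold (Proposition~\ref{prop:nogo}).

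The corrections are defined by a recursion that involves choices, and we do not obtain a closed formula for them. We also do not address their compatibility with the logarithmic degeneration formula.
\end{rmk}

The geometric content of Theorem~\ref{thm:main} lies in the following correspondence, which does not involve the Virasoro conjecture.

\begin{thm}\label{thm:corr}
\leavevmode
\begin{enumerate}
\item There is a local boundary operator $\sR$ with $\bZ^{X/D}=\sR\,(Z^X_{\bd})_{\bd\in\NN^r}$.
\item For every product $\partial$ of boundary derivatives there is a local boundary matrix $\sC_\partial$ with $(\partial Z^X_{\bd})_{\bd\in\ZZ^r}=\sC_\partial\,\bZ^{X/D}$. For $\partial=1$ and $\bd\in\NN^r$, its $(\bd,\lambda_{\bd})$ entry at $Q=0$, $\bv=0$ is $1/\prod_id_i!+O(\hbar)$.
\end{enumerate}
\end{thm}

For smooth $D$, this goes back to Maulik and Pandharipande \cite{MP}. Its operator form, and the idea of transporting $L_k^X$ through it, are due to \cite{GWY}. For simple normal crossings pairs, Maulik and Ranganathan \cite{MR2} proved that the logarithmic Gromov--Witten cycles are determined by the absolute theories of the strata. We need a form of their result that is linear in $Z^X$, has local coefficients, and holds in both directions. We prove it without a degeneration formula, by decomposing the intrinsic normal cone of the stack of maps to $[\mathbb A^r/\Gm^r]$. The main point is that the multiplicities of this cone depend only on the part of the curve near the boundary.

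\subsection{Applications}

Smooth projective toric varieties \cite{Iri} and rational surfaces \cite{Bay} have generically semisimple quantum cohomology. Theorem~\ref{thm:main}(4) and \cite{Giv,Tel} therefore give the following.

\begin{cor}
If $X$ has generically semisimple quantum cohomology, then $\Vir(X/D)$ holds for every simple normal crossings divisor $D$. This includes every such divisor in a smooth projective toric variety or rational surface.
\end{cor}

If the theorem of \cite{LW} is granted, the same argument gives $\Vir(X/D)$ for every pair. In even dimension, the constraints and the insertion equations eliminate all descendants of $1$ and of classes supported on $D$ (Proposition~\ref{prop:unique}).

\subsection{Organization of the paper}
Theorem~\ref{thm:corr} is proved in Section~\ref{sec:corr}. The operators are defined in Section~\ref{sec:construction}, where Theorem~\ref{thm:main} is deduced. Section~\ref{sec:examples} shows that derivatives are needed in the corrections and describes what the constraints determine.

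\section{Comparison of the logarithmic and absolute potentials}\label{sec:corr}

We use Borel--Moore homology of derived Artin stacks with complex coefficients \cite{Kh}; see \cite[Appendix~A]{MMSV} for a summary. It depends only on the classical truncation and satisfies Poincar\'e duality on smooth stacks. Quasi-smooth morphisms have Gysin pullbacks, which are functorial and commute with proper pushforward in derived Cartesian squares. For a representable quasi-smooth morphism to a smooth stack, the resulting virtual class is that of Behrend and Fantechi \cite{BF}. All cycles are locally finite. All curves are prestable, and may be disconnected or empty.

\subsection{Maps to the Artin fan}

Put $\cA=[\mathbb A^r/\Gm^r]$, and let $\partial\cA$ be the union of the coordinate divisors. The pair $(X,D)$ defines a smooth morphism $X\to\cA$ with relative tangent bundle $T_X(-\log D)$. Its restriction $D\to\partial\cA$ is the same datum as $(D,\cN)$.

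Let $S$ be a set with $\ell$ elements. Let $\fM_S$ be the stack of maps $\xi:C\to\cA$, where $C$ has \emph{contact markings} $x_h$ for $h\in S$ and any number of ordinary markings. Such a map consists of line bundles $K_i$ with sections $s_i$. Put $K=\bigoplus_iK_i$. The derived enhancement $\RR\fM_S$ is the total space of $R\pi_*K$ over the smooth stack $\mathfrak{Pic}$ of marked curves with $r$ line bundles.

Put $\cJ=\cA\times B\Gm$. Recording $\xi(x_h)$ and the tangent line at $x_h$ defines $\ev:\RR\fM_S\to\cJ^S$. For $\bw\in(\NN^r)^S$, let $\theta_{\bw}$ be the closed embedding of $\RR\fM_S$ into itself that regards $s_i$ as a section of $K_i(\sum_hw_{hi}x_h)$. The value of $\theta_{\bw}\xi$ at $x_h$ is $\epsilon_{w_h}(\ev_h\xi)$, where
\[
 \epsilon_w:\cJ\to\cA,\qquad
 \bigl((K_i,s_i)_i,T\bigr)\longmapsto(K_i\otimes T^{w_i},s_i')_i,\qquad
 s_i'=\begin{cases}s_i,&w_i=0,\\0,&w_i>0.\end{cases}
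\]

Now suppose that every $w_h$ is nonzero. Put $J_w=X\times_{\cA,\epsilon_w}\cJ$ and $J_{\bw}=\prod_hJ_{w_h}$. The stack $J_w$ is smooth over $\cJ$, and it is a vector bundle over $D_w\times B\Gm$. Hence $H^*(J_w)=H^*(D_w)[\psi]$, where $\psi=-c_1(T)$.

For a stack $Y$ over $\RR\fM_S$, let $Y^X$ be the derived stack of lifts of $\theta_{\bw}\xi$ to a stable map $f:C\to X$. The projection $q:Y^X\to Y$ is quasi-smooth, with tangent complex $R\pi_*f^*T_X(-\log D)$. There is an evaluation map $Y^X\to J_{\bw}$.

A \emph{model} is a morphism $\cP=[P/\Gm^{r\ell}]\to\cA^S$, where $P\to\mathbb A^{r\ell}$ is a projective birational toric morphism and $P$ is smooth. A subscript $\cP$ denotes base change along the model. It is taken in the derived sense for derived stacks and in the classical sense otherwise.

Let $\fU_S\subset\fM_S$ be the open substack where each $s_i$ has finitely many zeros, none of them at a contact marking. It parametrizes marked curves with $r$ effective Cartier divisors, so it is smooth of dimension $3g-3+n+\ell+\deg K$. It is also open in $\fM_{S,\cP}$. Let $\fV_{\cP}\subset\fM_{S,\cP}$ be its closure.

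\subsection{Naive and logarithmic series}

A \emph{contact datum} of length $\ell$ is a triple $\sa=(\bw,\cP,\alpha)$ with $\alpha\in H^*(J_{\bw,\cP})$. We omit $\cP$ when it is trivial. Define
\[
 Z^{\nv}_{\bd}(\sa)=\sum_{g,n}\ \sum_{D\cdot\beta=\bd}\frac{\hbar^{g-1}Q^\beta}{n!}
 \int_{q^![\RR\fM_{S,\cP}]}\ev^*\alpha\prod_{j=1}^n\ev_j^*\bt(\psi_j).
\]
Define $Z^{\log}_{\bd}(\sa)$ in the same way, using $q^![\fV_{\cP}]$. Each integral is taken over the part with the given $(g,n,\beta)$, which is a proper Deligne--Mumford stack. On $\fV_{\cP}$, each $K_i$ has nonnegative degree on each connected component of $C$. Thus $Z^{\log}_{\bd}(\sa)=0$ unless $|\bw|:=\sum_hw_h\le\bd$ componentwise.

Imposing tangency by the vanishing of jets goes back to Gathmann \cite{Gat}, and the term \emph{naive} follows \cite{NR}.

\begin{lem}\label{lem:naive}
Let $\sigma:J_{\bw,\cP}\to J_{\bw}$ be the projection. Then $Z^{\nv}_{\bd}(\bw,\cP,\alpha)=Z^{\nv}_{\bd}(\bw,\sigma_*\alpha)$. Moreover, $Z^{\nv}_{\bd}(\bw,\bigotimes_h\gamma_h\psi^{m_h})$ is obtained from $Z^X_{\bd}$ by adding the $\ell$ insertions
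\[
 \psi^{m_h}\,\iota_*\gamma_h\prod_{i=1}^r\ \prod_{0<j<w_{hi}}\bigl([D_i]+j\psi\bigr),
 \qquad \iota:D_{w_h}\hookrightarrow X.
\]
\end{lem}

\begin{proof}
The stack $(\RR\fM_{S,\cP})^X$ is the derived base change of $(\RR\fM_S)^X$ along the proper morphism $\sigma$ between smooth stacks. This gives the first assertion.

In the derived space of stable maps to $X$, the stack $(\RR\fM_S)^X$ is the derived zero locus of the sections of $f^*\cO(D_i)|_{w_{hi}x_h}$ given by the equations of the $D_i$. These bundles have filtrations with line quotients of first Chern class $[D_i]+j\psi$, for $0\le j<w_{hi}$. The quotients with $j=0$ cut out the derived preimage of $\prod_hD_{w_h}$. The remaining quotients contribute their Euler classes. The projection formula finishes the proof.
\end{proof}

Call a datum \emph{basic} if $\cP$ is trivial, each $w_h$ is a multiple of a unit vector, and $\alpha$ is a tensor product of basis elements of the $H^*(D_{w_h})$. The polynomials $\prod_{0<j<m}([D_i]+j\psi)$, for $m\ge1$, form a basis of $H^*(D_i)[\psi]$ over $H^*(D_i)$. Also, each $\iota$ factors through some $D_i$. We obtain the following.

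\begin{cor}\label{cor:basic}
Every naive series of length $\ell$ is a finite linear combination of $\ell$-fold boundary derivatives of $Z^X_{\bd}$. Every such derivative is a finite linear combination of basic naive series of length $\ell$. In both cases the coefficients are complex numbers and the formula is local.
\end{cor}

\begin{lem}\label{lem:log}
If $\lambda=((w_h,\delta_h))_h$, then $Z^{\log}_{|\lambda|}(\bw,\bigotimes_h\delta_h)=Z_\lambda$.
\end{lem}

\begin{proof}
Let $\fM^{\log}$ be the stack of minimal logarithmic maps to $\cA$ with contact orders $\bw$. By Abramovich and Wise \cite{AW}, it is logarithmically smooth, and the virtual class of $\Mbar^\bullet(X/D)$ is the virtual pullback of $[\fM^{\log}]$. Since $X\to\cA$ is strict, $\Mbar^\bullet(X/D)=\Mbar^\bullet(X)\times_{\fM_S}\fM^{\log}$.

The forgetful map $\fM^{\log}\to\fM_S$ is proper. To see this, write each line bundle of a given point of $\fM_S$ as $A_i\otimes B_i^{-1}$, with $A_i$ and $B_i$ very ample and without higher cohomology. This embeds $C$ in the $r$th power of the total space of $\cO(1,-1)$ over $\PP^N\times\PP^N$. Let $Y$ be the product of the projective completions, with the zero sections as boundary. Along $C$, its logarithmic tangent bundle is a quotient of a sum of copies of the $A_i$ and $B_i$. So $\Mbar^\bullet(Y)\to\fM_S$ is smooth at this embedding. Properness now descends from properness of the spaces of stable logarithmic maps to $Y$ \cite{AC,GS}.

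The locus with trivial logarithmic structure is dense in $\fM^{\log}$. It is the stack of smooth marked curves, and it maps isomorphically onto a dense open substack of $\theta_{\bw}\fU_S$ in degree $|\bw|$. Hence $[\fM^{\log}]$ pushes forward to $[\theta_{\bw}\fV]$ in this degree. The lemma follows by base change.
\end{proof}

When $|\bw|\ne\bd$, some intersection points with $D$ are unmarked. They can be marked one at a time by a divisor equation.

\begin{lem}\label{lem:divisor}
Let $\alpha\in H^*(\prod_hD_{w_h})$ and $f_i=d_i-\sum_hw_{hi}$. Then
\[
 f_i\,Z^{\log}_{\bd}(\bw,\alpha)
 =Z^{\log}_{\bd}\bigl((\bw,e_i),\alpha\otimes1\bigr)
 -\sum_{m\ge1}Z^{\log}_{\bd}\bigl((\bw,e_i),\alpha\otimes\bt_m|_{D_i}\psi^{m-1}\bigr).
\]
Moreover, $L^X_{-1}\bZ^{X/D}=0$.
\end{lem}

\begin{proof}
Write $V_{\bw}$ for $q^![\fV]$, viewed on the space of stable maps with $x_h$ mapping to $D_{w_h}$. The universal curve over $\fM_S$ is \'etale over the stack with one more marking, compatibly with the stacks of lifts to $X$, as in \cite{Beh}. Now $\theta_{\bw}\fV$ is the closure of the locus where $C$ is smooth, the vanishing orders at the $x_h$ are exactly $w_h$, and all other zeros of $\prod_is_i$ are simple and unmarked. Closure commutes with \'etale pullback. This has two consequences.
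\begin{enumerate}
\item[(i)] With one more ordinary marking, the corresponding cycle on the universal curve is the flat pullback of $[\theta_{\bw}\fV]$. So $V_{\bw}$ is compatible with pullback under forgetting an ordinary marking.
\item[(ii)] With one more marking $y$ of contact order $e_i$, the corresponding cycle has degree $f_i$ over $[\theta_{\bw}\fV]$. The connected component of $C$ containing $y$ is not contracted, so $y$ can be forgotten. Thus $\pi_*V_{(\bw,e_i)}=f_iV_{\bw}$, where $\pi$ forgets $y$.
\end{enumerate}
Let $\delta_j$ be the divisor where $y$ meets the $j$th ordinary marking. These divisors are disjoint, and $\psi_j^m=\pi^*\psi_j^m+\delta_j\pi^*\psi_j^{m-1}$ for $m\ge1$. By (i), $\delta_j\cap V_{(\bw,e_i)}$ is the class $V_{(\bw,e_i)}$ with the $j$th marking omitted. Under this identification $\pi^*\psi_j$ becomes $\psi_y$. Together with (ii), this gives the formula. The string equation follows from (i) in the usual way.
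\end{proof}

\subsection{Locality of the normal cone}

Fix $S$ and $\cP$, and put $x=\sum_{h\in S}x_h$. The stack $\fS=\mathfrak{Pic}\times_{B\Gm^{r\ell}}\cP$ is smooth, and a point of it prescribes the values of the $s_i$ along $x$. Hence $\RR\fM_{S,\cP}\to\fS$ is representable, with tangent complex $R\pi_*K(-x)$. Let
\[
 \fC\subset\fE:=h^1/h^0\bigl(R\pi_*K(-x)\bigr)
\]
be the relative intrinsic normal cone, so that $[\RR\fM_{S,\cP}]=0^![\fC]$. The cone has pure dimension
\begin{equation}\label{eq:dimC}
 \dim\fS=(3+r)(g-1)+n+(1+r)\ell .
\end{equation}
A point of $\fE$ is a pair $(\xi,o)$ with $o\in H^1(C,K(-x))$. Let $\mu(\xi,o)$ be the Samuel multiplicity of $\fC$ at this point, computed on any smooth chart. Set $\mu=0$ outside $\fC$.

For a point $\xi$, let $C_\partial$ be the union of the components of $C$ on which some $s_i$ vanishes identically. Let $C_0$ be the union of the other components. Label the nodes in $C_0\cap C_\partial$ by $1,\dots,p$. Write $S=S_0\sqcup S_\partial$ according to the positions of the contact markings, and put
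\[
 S'=S_0\sqcup\{1,\dots,p\},\qquad \ell'=|S'|.
\]
Then $S'$ indexes smooth points $x_h$ of $C_0$. Let $u_h\in\NN^r$ be the vector of vanishing orders of the $s_i|_{C_0}$ at $x_h$. It is nonzero at each of the $p$ nodes. We call $\tau=(S_0,S_\partial,p,\bu)$ the \emph{type}.

Let $\fB_\tau$ be the stack of the following data:
\begin{enumerate}
\item[(a)] a map $\xi_\partial:C_\partial\to\partial\cA$ from a nonempty curve, marked by $S_\partial$, by $\{1,\dots,p\}$, and by any number $n_\partial$ of ordinary markings;
\item[(b)] a point $z\in\cJ^{S'}$ and, for $1\le h\le p$, an isomorphism of $\epsilon_{u_h}(z_h)$ with the value of $\xi_\partial$ at the marking $h$;
\item[(c)] a lift to $\cP$ of the point of $\cA^S$ with coordinates $\epsilon_{u_h}(z_h)$ for $h\in S_0$ and $\xi_\partial(x_h)$ for $h\in S_\partial$.
\end{enumerate}
For each shuffle of the ordinary markings, gluing $\theta_{\bu}\xi_0$ to $\xi_\partial$ defines a morphism
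\[
 \gl:\fM_{S'}\times_{\cJ^{S'}}\fB_\tau\longrightarrow\fM_{S,\cP}.
\]
It is finite, because it is a closed embedding followed by a base change of the gluing map of curves. Every point with $C_\partial\ne\varnothing$, together with a labelling of its $p$ nodes, comes from a unique type, shuffle and point $(\xi_0,b)$ with $\xi_0\in\fU_{S'}$.

On $\fB_\tau$, put $\fE_\partial=h^1/h^0\bigl(R\pi_*(K(-x)|_{C_\partial})\bigr)$. With $x'=\sum_{h\in S'}x_h$, there is an exact sequence
\begin{equation}\label{eq:restrict}
 0\to K|_{C_0}(-x')\to K(-x)\to K(-x)|_{C_\partial}\to0.
\end{equation}
It shows that restriction to $C_\partial$ is a smooth surjection
\begin{equation}\label{eq:res}
 \gl^*\fE\longrightarrow\fM_{S'}\times_{\cJ^{S'}}\fE_\partial .
\end{equation}

\begin{lem}\label{lem:local}
Let $\xi=\gl(\xi_0,b)$ with $\xi_0\in\fU_{S'}$. Then $\mu(\xi,o)$ depends only on the point $(b,o|_{C_\partial})$ of $\fE_\partial$. In particular, it is independent of the genus, the degrees and the ordinary markings of $\xi_0$.
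\end{lem}

\begin{proof}
\emph{Step 1: obstructions.} The absolute obstruction space of $\RR\fM_{S,\cP}$ at $\xi$ is the quotient of $H^1(C,K(-x))$ by the image of the tangent space of $\fS$. We claim that it is a quotient of $H^1(C_\partial,K(-x))$.

By \eqref{eq:restrict}, we must show that the image of $H^1(C_0,K(-x'))$ is killed. Multiplication by $s_i$ maps $H^1(C_0,\cO(-x'))$ onto $H^1(C_0,K_i(-x'))$, since $s_i$ has finitely many zeros on $C_0$. A class in the former group gives a first-order deformation of $K_i$ that is trivialized along $x$. Keeping the point of $\cP$ fixed, we obtain a tangent vector of $\fS$. Its image in $H^1(C,K(-x))$ is, up to sign, the product of the class with $s_i$. This proves the claim.

\smallskip
\emph{Step 2: equations.} Choose a divisor $A$ of distinct nonspecial points of $C_\partial$ with $H^1(C_\partial,K(A-x))=0$. Treat these points as further ordinary markings; this is a smooth base change. Let $\fM^+$ be the derived stack of the same data, but with $s_i$ a section of $K_i(A)$. By Step~1 applied to $K(A)$, it is smooth at $\xi$. Our stack is the derived zero locus in $\fM^+$ of the section
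\[
 \kappa=s|_A\quad\text{of the vector bundle}\quad F=\pi_*\bigl(K(A)|_A\bigr).
\]
Let $C_\kappa\subset F$ be the normal cone of this zero locus.

Pass to a smooth chart of $\fS$. Both $C_\kappa$ and $\fC$ are then inverse images of the absolute intrinsic normal cone, under smooth maps from $F$ and $\fE$ to the absolute obstruction bundle stack \cite{BF}. At $\xi$, the first of these maps factors through the second, by the connecting homomorphism $F_\xi\to H^1(C,K(-x))$. By the choice of $A$, the composite $F_\xi\to H^1(C_\partial,K(-x))$ is onto. Choose $\varphi\in F_\xi$ over $o|_{C_\partial}$. By Step~1, $\varphi$ and $o$ have the same image in the absolute obstruction space. Hence
\begin{equation}\label{eq:mult}
 \mu(\xi,o)=\operatorname{mult}_{(\xi,\varphi)}C_\kappa .
\end{equation}
The choices of $A$ and $\varphi$ involve only $(b,o|_{C_\partial})$.

\smallskip
\emph{Step 3: restriction to a neighbourhood.} Put $Z=C_\partial\cup\{x_h:h\in S_0\}$. Let $U\subset C$ be the union of $C_\partial$ with small analytic discs in $C_0$ around the $x_h$, $h\in S'$. We choose the discs so that $U\smallsetminus Z$ contains no node, no marking and no zero of any $s_i$. Let $\Def(U)$ be the groupoid of deformations over Artin rings of $U$, its markings, the pairs $(K_i(A),s_i)|_U$ and the lift to $\cP$. We claim that restriction from the deformations of $\xi$ in $\fM^+$ to $\Def(U)$ is formally smooth.

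Take a small extension $R'\to R$, a deformation of $\xi$ over $R$, and a lift to $R'$ of its restriction to $U$. On $C\smallsetminus Z$, the data amount to a marked nodal curve with $r$ relative Cartier divisors of finite support. These lift to $R'$. On $U\smallsetminus Z$, the two lifts are deformations of a union of punctured discs with no further structure. This space is smooth and Stein, so the given isomorphism between them over $R$ extends to $R'$. Gluing gives the required deformation over $R'$, which is algebraic by GAGA.

\smallskip
\emph{Step 4: comparison.} Let $\xi^1$ and $\xi^2$ have the same $b$. This identifies their tangent lines at each $x_h$, $h\in S'$. Choose isomorphisms of discs with these derivatives. On each disc, $(K_i,s_i)$ is $\cO(u_{hi}x_h)$ with its canonical section. We thus obtain an identification of the two neighbourhoods $U$ with all their data.

Let $Y^1$ and $Y^2$ be the completions of smooth charts of $\fM^+$ at the two points. They are smooth formal schemes. By Step~3, the functor $G=Y^1\times_{\Def(U)}Y^2$ is formally smooth over both. Lift the first infinitesimal neighbourhood of the origin in each $Y^j$ to $G$. Taking the fibre product of the two rings over $\C$, we get a point of $G$ over a ring $\C[[y_1,\dots,y_N]]/\mathfrak m^2$. Since $G$ is formally smooth, this point extends order by order to $T=\operatorname{Spf}\C[[y_1,\dots,y_N]]$.

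Both maps $T\to Y^j$ are surjective on tangent spaces, so they are projections in suitable coordinates. The pair $(F,\kappa)$ depends only on the restriction to $U$, so its two pullbacks to $T$ are isomorphic, compatibly with $\varphi$. Normal cones commute with flat base change. Multiplicities are unchanged by completion and by adjoining variables. The lemma now follows from \eqref{eq:mult}.
\end{proof}

Let $\fE_\partial^\circ\subset\fE_\partial$ be the open substack where $z$ lies over the open point of $\cA^{S'}$. Restricting \eqref{eq:res} to $\fU_{S'}$ and projecting gives a smooth surjection $\varpi$ onto $\fE^\circ_\partial$.

\begin{prop}\label{prop:cone}
There are cycles $\fN_\tau$ on $\fE_\partial^\circ$ such that
\[
 [\fC]=[\fE|_{\fV_{\cP}}]+\sum_{\tau,\ \mathrm{shuffles}}\frac1{p!}\,
 \gl_*\overline{\varpi^*\fN_\tau}.
\]
\end{prop}

\begin{proof}
Where $C_\partial=\varnothing$, the cokernel of each $s_i:\cO_C\to K_i$ has finite support, so $\RR\fM_S\to\cA^S$ is smooth. On this locus $\RR\fM_{S,\cP}$ is therefore smooth over $\cP$. It follows that $\fU_S$ is dense there and that $\fC=\fE$. This accounts for the first term.

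Fix a type $\tau$. By Lemma~\ref{lem:local}, the pullback of $\mu$ descends along $\varpi$ to a constructible function $\bar\mu$ on $\fE_\partial^\circ$. Its support is closed because $\varpi$ is open and surjective. By the dimension of $\fU_{S'}$ and Riemann--Roch on $C_0$, the relative dimension of $\varpi$ is
\[
 (3+r)(g_0-1)+n_0+(2+r)\ell'-\sum_{h,i}u_{hi}.
\]
Here $g_0$ and $n_0$ refer to $C_0$. We have $n-n_0=n_\partial$ and $g-g_0=g_\partial-1+p$, where $g_\partial$ is the genus of $C_\partial$. So the difference $c$ between \eqref{eq:dimC} and this relative dimension is a locally constant function on $\fB_\tau$.

Let $\fN_\tau$ be the sum of the $c$-dimensional components of the support of $\bar\mu$, each weighted by the generic value of $\bar\mu$. Since $\gl$ is finite, the components of $\varpi^*\fN_\tau$ are exactly those components of the preimage of $\fC$ that dominate a component of $\fC$. The generic value of $\mu$ on a component of $\fC$ is its coefficient in $[\fC]$. Finally, a general point of such a component has $p!$ preimages, one for each labelling of its nodes.
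\end{proof}

\subsection{Splitting off the boundary}

The closures in Proposition~\ref{prop:cone} need not be fibre products, but they become so after the evaluation maps are flattened. Flattening plays the same role in the logarithmic gluing formulas of \cite{Ran,MR1}. The next proof is the Hilbert scheme argument of Tevelev \cite{Tev}.

\begin{lem}\label{lem:flat}
Let $\fY$ be an integral stack of finite type, and let $\fY\to\cA^{S'}$ send the generic point to the open point. There is a model $\cP'$ such that the closure in $\fY_{\cP'}$ of the preimage of the open point is flat over $\cP'$.
\end{lem}

\begin{proof}
Put $N=r\ell'$ and $T=\Gm^N$. Cover $\fY$ by finitely many smooth affine charts $Y$ on which the morphism is given by $f:Y\to\mathbb A^N$. Its base change to $\mathbb A^N$ is the map $Y\times T\to\mathbb A^N$, $(y,t)\mapsto tf(y)$. Let $\overline Y$ be a projective closure, and let $\Gamma\subset\overline Y\times\PP^N$ be the closure of the fibre over $1$. The fibre over $t\in T$ has closure $t\Gamma$.

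The maps $t\mapsto[t\Gamma]$ to the Hilbert schemes are equivariant. Resolving the closure of their joint graph over $\mathbb A^N$ gives a smooth toric variety $P'$, projective over $\mathbb A^N$, to which they all extend. Each resulting family is flat over $P'$, so it is the closure of its part over $T$. Its intersection with $Y\times T\times P'$ is a smooth chart of the required closure, pulled back to $P'$.
\end{proof}

\begin{defn}
Fix $\bd$ and $\ell$. A \emph{remainder of length $\ell$} is a local expression
\[
 \sum c\;Q^\beta\,\bv^M\hbar^a\,Z^{\log}_{\bd-D\cdot\beta}(\sa'),\qquad c\in\C,
\]
with $\beta\in H_2(D,\ZZ)$ effective and with finitely many terms for each $(\beta,M,a)$. If $\sa'$ has contact orders $\bw'$ and length $\ell'$, we require
\begin{equation}\label{eq:remainder}
\begin{gathered}
 |\bw'|\le\bd-D\cdot\beta,\qquad a\ge-\deg\beta-|M|-\ell,\\
 2a-\ell'>-\ell\quad\text{when }\beta=0\text{ and }M=0.
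\end{gathered}
\end{equation}
We write $\equiv$ for equality up to such a remainder.
\end{defn}

\begin{prop}\label{prop:split}
For every contact datum $\sa$ of length $\ell$ and every $\bd\in\ZZ^r$, we have $Z^{\nv}_{\bd}(\sa)\equiv Z^{\log}_{\bd}(\sa)$.
\end{prop}

\begin{proof}
Write $\sa=(\bw,\cP,\alpha)$, and apply $q^!0^!$ to Proposition~\ref{prop:cone}. The first term gives $Z^{\log}_{\bd}(\sa)$. For a type $\tau$, put $w'_h=w_h+u_h$ for $h\in S_0$, and $w'_h=u_h$ at the nodes. The restriction of $\theta_{\bw}\gl(\xi_0,b)$ to $C_0$ is then $\theta_{\bw'}\xi_0$.

\smallskip
\emph{The boundary factor.} Let $B\to\fB_\tau$ be the derived stack whose points consist of a lift of $\theta_{\bw}\xi_\partial$ to a stable map to $X$, and a lift to $X$ of $\epsilon_{w'_h}(z_h)$ for each $h\in S_0$. It is quasi-smooth over $\fB_\tau$. All these lifts take values in $D=X\times_{\cA}\partial\cA$, so $B$ depends only on $(D,\cN)$. There are evaluation maps
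\[
 J_{\bw,\cP}\longleftarrow B\longrightarrow J_{\bw'}.
\]
At a marking $h\in S_0$, the left map uses the morphism $J_{w_h+u_h}\to J_{w_h}$ induced by $\epsilon_{u_h}$ and the tangent line. A stable lift of the glued map is the same as a stable lift of $\theta_{\bw'}\xi_0$ and a point of $B$, with the same image in $J_{\bw'}$. This holds for the derived stacks as well, because the glued curve is a pushout.

Fix $g_\partial$, $n_\partial$ and the class $\beta\in H_2(D,\ZZ)$ of $C_\partial$. These are open and closed conditions on $B$. Then $B\to J_{\bw'}$ is proper, since the space of stable maps to $D$ and the morphism $\cP\to\cA^S$ are proper. We may replace $\fB_\tau$ by an open substack of finite type containing the image of $B$. Only finitely many components of $\fN_\tau$ remain. Let $\fN^\circ$ be one of them.

\smallskip
\emph{Flattening.} By Lemma~\ref{lem:flat}, there is a model $\cP'$ such that the closure $\fN$ of $\fN^\circ$ in $(\fE_\partial)_{\cP'}$ is flat over $\cP'$. It is then flat over $\cJ'=\cP'\times B\Gm^{\ell'}$. This choice does not involve $C_0$. The stack
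\[
 \fY=\fV_{\cP'}\times_{\cJ'}\fN
\]
is flat over $\fV_{\cP'}$, so $\fU_{S'}\times_{\cJ^{S'}}\fN^\circ$ is dense in it. It is also proper over $\fM_{S'}\times_{\cJ^{S'}}\fE_\partial$. Therefore $\overline{\varpi^*\fN^\circ}$ is the pullback along \eqref{eq:res} of the pushforward of $[\fY]$. The map \eqref{eq:res} respects zero sections. So the contribution of $\fN^\circ$ is computed by intersecting $[\fY]$ with the zero section of $\fE_\partial$ and applying $q^!$.

\smallskip
\emph{Splitting.} Put
\[
 J'=J_{\bw',\cP'},\qquad V=(\fV_{\cP'})^X,\qquad W=\fN\times_{\fE_\partial}B.
\]
Here $V$ is formed using $\bw'$, and $W$ is the derived fibre product along the zero section. Give $V$ and $W$ the Gysin pullbacks $[V]$ and $[W]$ of $[\fV_{\cP'}]$ and $[\fN]$. By the description of lifts above, the class we need is the Gysin pullback of $[\fY]$ to $V\times_{J'}W$.

The morphism $J'\to\cJ'$ is smooth. Hence $V$ and $W$ are quasi-smooth over $\fV_{\cP'}\times_{\cJ'}J'$ and $\fN\times_{\cJ'}J'$, respectively. The latter stack is flat over the smooth stack $J'$, so
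\[
 [\fY\times_{\cJ'}J']=\Delta_{J'}^!\bigl([\fV_{\cP'}\times_{\cJ'}J']\times[\fN\times_{\cJ'}J']\bigr).
\]
By functoriality of Gysin pullbacks, our class is $\Delta_{J'}^!([V]\times[W])$.

The insertion $\alpha$ and the ordinary insertions on $C_\partial$ are pulled back from $W$. The other ordinary insertions are pulled back from $V$. Since $\fN^\circ$ is irreducible, each ordinary marking of $C_\partial$ maps on $W$ to a fixed component $D_i$, and we choose one for each marking. So these insertions involve only $\bv$. The map $W\to J'$ is proper, and we define $\alpha'(\bv)\in H^*(J')$ as the Poincar\'e dual of
\[
 (W\to J')_*\Bigl(\alpha\prod_{j=1}^{n_\partial}\ev_j^*\bv(\psi_j)\cap[W]\Bigr).
\]
Now sum over the shuffles and over the genus, class and markings of $C_0$. By the projection formula, the contribution of $\fN^\circ$ is its coefficient in $\fN_\tau$ times
\[
 \frac{Q^\beta\hbar^{a}}{p!\,n_\partial!}\,
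 Z^{\log}_{\bd-D\cdot\beta}\bigl(\bw',\cP',\alpha'(\bv)\bigr),
 \qquad a=g_\partial-1+p.
\]
We expand $\alpha'(\bv)$ in monomials $\bv^M$, with $|M|=n_\partial$. The resulting expression is local.

\smallskip
\emph{Bounds.} Terms that violate the first inequality of \eqref{eq:remainder} vanish, and we omit them. Every $w_h'$ is nonzero, so only finitely many types remain for each $\beta$. This gives the required finiteness.

A connected component of $C_\partial$ contributes negatively to $a$ only if it is rational and does not meet $C_0$. It then contributes $-1$, and by stability it has positive degree or carries a marking. This gives the second inequality.

If $\beta=0$ and $M=0$, then $C_\partial$ is a nonempty stable curve with $p+|S_\partial|$ markings. Since $\ell'=\ell-|S_\partial|+p$, we get
\[
 2a-\ell'+\ell=2g_\partial-2+p+|S_\partial|>0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:corr}}

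Let $\sa$ have length $\ell$. Proposition~\ref{prop:split} and Corollary~\ref{cor:basic} give
\[
 Z^{\log}_{\bd}(\sa)\equiv Z^{\nv}_{\bd}(\sa)
 =\sum_jc_jZ^{\nv}_{\bd}(\sa_j)\equiv\sum_jc_jZ^{\log}_{\bd}(\sa_j),
\]
where the $\sa_j$ are basic of length $\ell$. In the last sum we keep only the data with $|\bw|\le\bd$, since the other terms vanish. There are finitely many such basic data, and none unless $\bd\in\NN^r$.

To each of them we may apply Proposition~\ref{prop:split} once more. Alternatively, we may apply Lemma~\ref{lem:divisor} until $|\bw|=\bd$, and then apply Lemma~\ref{lem:log}. The extra terms in Lemma~\ref{lem:divisor} have $M\ne0$, so they are remainders. We obtain two rules:
\begin{equation}\label{eq:rules}
 Z^{\log}_{\bd}(\sa)\equiv\sum_jc_jZ^{\nv}_{\bd}(\sa_j),
 \qquad\qquad
 Z^{\log}_{\bd}(\sa)\equiv\sum_{|\lambda|=\bd}c_\lambda Z_\lambda .
\end{equation}
In the first rule, the $\sa_j$ lie in the finite set just described.

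Choose one of the rules, and apply it repeatedly to the terms of the remainder. We check that this converges. Fix $\beta$ and $M$, and consider the chains of substitutions whose accumulated monomial in $Q$ and $\bv$ is $Q^\beta\bv^M$. By the first inequality in \eqref{eq:remainder}, the lengths $\ell'$ along these chains are bounded. Let $a$ be the accumulated exponent of $\hbar$. At most $\deg\beta+|M|$ steps introduce a factor in $Q$ or $\bv$, and each of these lowers $2a-\ell'$ by at most a fixed amount. Every other step increases $2a-\ell'$. Hence $a$ is bounded below, and only finitely many chains have $a$ below a given bound. The iteration therefore converges, and the coefficient of each $Q^\beta\bv^M$ is a Laurent series in $\hbar$.

Apply the first rule to $Z_\lambda$, using Lemma~\ref{lem:log}. For each $\beta$, only finitely many basic naive series occur, all with degree in $\NN^r$. By Corollary~\ref{cor:basic}, this proves (1).

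For (2), write $\partial Z^X_{\bd}$ as a combination of naive series by Corollary~\ref{cor:basic}. Apply Proposition~\ref{prop:split}, and then iterate the second rule. For $\partial=1$ and $\bd\in\NN^r$, we start with the datum of length zero:
\[
 Z^X_{\bd}\equiv Z^{\log}_{\bd}(\varnothing)\equiv\frac{Z_{\lambda_{\bd}}}{\prod_id_i!}.
\]
Every later term that is constant in $Q$ and $\bv$ has $2a>\ell'\ge0$, so it is divisible by $\hbar$. \qed

\begin{rmk}
The second rule in \eqref{eq:rules} applies to every contact datum. Thus invariants with descendants at the contact markings, or with insertions from a model $J_{\bw,\cP}$, are linear combinations of the $Z_\lambda$ with local coefficients. This is why the state space need not be enlarged.
\end{rmk}

\section{Construction of relative Virasoro operators}\label{sec:construction}

\subsection{Commutators with boundary operators}

\begin{lem}\label{lem:algebra}
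Local boundary operators are closed under composition and under taking the commutator with $L_k^X$. The difference $L_k^X-L_k^{X/D,\log}$ is a local boundary operator.
\end{lem}

\begin{proof}
We have $[\partial_{m,\nu_*\gamma},\bv_{m'}]=\delta_{mm'}\,\nu^*\nu_*\gamma$. The map $\nu^*\nu_*$ is local. Its diagonal entries are multiplication by $c_1(\cO(D_i)|_{D_i})$, and its other entries are restriction to $D_i\cap D_j$ followed by pushforward. In a composition, each $Q^\beta\bv^M$ receives finitely many contributions, because the $p_{\beta,M}$ are polynomials. This proves closure under composition.

The maps $\nu^*$ and $\nu_*$ have Hodge bidegrees $(0,0)$ and $(1,1)$. They intertwine multiplication by $\rho$ with multiplication by $\nu^*\rho$, which is local by adjunction. By the projection formula,
\begin{equation}\label{eq:diag}
 (\nu^*\otimes1)[\Delta_X]=(1\otimes\nu_*)[\Delta_{\widetilde D}],
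\end{equation}
and similarly with the factors exchanged. These identities hold in each Hodge type separately.

It follows from \eqref{eq:L} that $[L_k^X,\partial_{m,\nu_*\gamma}]$ is a local linear combination of boundary derivatives and coordinates of $\hbar^{-1}\bv_0$. Next consider the commutator of $L_k^X$ with a coordinate of $\bv_m$. The first-order part of $L_k^X$ contributes a constant and coordinates of $\bv_{m'}$ with $m-k\le m'\le m+1$. By \eqref{eq:diag}, the second-order part contributes boundary derivatives. The constant and the derivatives occur only for $m\le k+1$. The Leibniz rule now proves the assertion about commutators, again with finitely many contributions to each monomial.

Finally, put $\rho_{\log}=\rho-\nu_*1$. Then
\[
 (\rho^i-\rho_{\log}^i)\,\phi=\nu_*(\chi_i\,\nu^*\phi),\qquad
 \chi_i=\nu^*\sum_{j=0}^{i-1}\rho^j\rho_{\log}^{\,i-1-j}.
\]
Substitute this in \eqref{eq:L}, using \eqref{eq:diag} in the second-order term. Every nonscalar term of $L_k^X-L_k^{X/D,\log}$ is then a local boundary operator. For the scalar term, use $c(T_X)=c(T_X(-\log D))\prod_i(1+[D_i])$. It expresses $\varepsilon^X-\varepsilon^{X/D,\log}$ as a sum of integrals over the $D_i$ of classes determined by $D\to\partial\cA$.
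\end{proof}

\subsection{The construction}

Let $\sR$ be as in Theorem~\ref{thm:corr}. Let $\sC$ consist of the rows of $\sC_1$ indexed by $\NN^r$, and put $Z^X_+=(Z^X_{\bd})_{\bd\in\NN^r}$. Then
\begin{equation}\label{eq:CR}
 \sC\,\bZ^{X/D}=Z^X_+,\qquad \sR\,Z^X_+=\bZ^{X/D}.
\end{equation}

We first arrange that $\sC$ and $\sR$ commute with $L^X_{-1}$. Let $u$ be the power series without constant term that solves $u=\sum_mt^0_mu^m/m!$. It is a function of $\bv$, since $t^0_m$ is the coefficient of $1$ in $\bt_m|_{D_1}$. Differentiating its equation gives $[L_{-1}^X,u]=-1$. For a boundary operator $\mathsf A$, put
\[
 \Pi(\mathsf A)=\sum_{j\ge0}\frac{u^j}{j!}\,(\operatorname{ad}L^X_{-1})^j(\mathsf A).
\]
By Lemma~\ref{lem:algebra}, $\Pi$ preserves local boundary operators. It also preserves boundary matrices, and does not change their values at $\bv=0$. The commutator $[L_{-1}^X,\Pi(\mathsf A)]$ telescopes to zero. Both potentials satisfy the string equation, so \eqref{eq:CR} remains true for $\Pi(\sC)$ and $\Pi(\sR)$. We replace $\sC$ and $\sR$ by these.

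Write a state-valued series as $\bF=(\bF',\bF'')$, where $\bF'=(F_{\lambda_{\bd}})_{\bd\in\NN^r}$ collects the transverse entries. Accordingly, write $\sC\bF=\sC'\bF'+\sC''\bF''$, and let $\sR''$ consist of the nontransverse rows of $\sR$. Define
\[
 \sU\bF=\bigl(\sC\bF,\ \bF''-\sR''\sC\bF\bigr).
\]
The $Q^0$ part of $\sC'$ is diagonal. By Theorem~\ref{thm:corr}(2), its diagonal entries are units of $\KK[[\bv]]$. Hence $\sC'$ is invertible, and $\sU$ has the local inverse
\[
 \sU^{-1}\bG=\Bigl((\sC')^{-1}\bigl(\bG'-\sC''(\bG''+\sR''\bG')\bigr),\ \bG''+\sR''\bG'\Bigr).
\]
By \eqref{eq:CR},
\begin{equation}\label{eq:UZ}
 \sU\,\bZ^{X/D}=(Z^X_+,0).
\end{equation}
We define
\begin{equation}\label{eq:def}
 L_k^{X/D}=\sU^{-1}L_k^X\,\sU .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

By \eqref{eq:def},
\[
 \Delta L_k=\bigl(L_k^X-L_k^{X/D,\log}\bigr)+\sU^{-1}[L_k^X,\sU].
\]
This is a local boundary operator by Lemma~\ref{lem:algebra}. Both terms vanish for $k=-1$. This proves (1). Part (2) follows by conjugating the absolute relations.

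For (3), note that $\partial_{m,\nu_*\gamma}\bZ^{X/D}=\partial_{m,\nu_*\gamma}\sR Z^X_+$. Write $\partial_{m,\nu_*\gamma}\sR$ in the form of Definition~\ref{def:boundary}, and replace each derivative of $Z^X_+$ using Theorem~\ref{thm:corr}(2). The result is $P_{m,\gamma}\bZ^{X/D}$ for a local boundary matrix $P_{m,\gamma}$. Now let $\bF$ be any solution of \eqref{eq:insertion}. By the Leibniz rule and induction, every product of boundary derivatives acts on $\bF$ as a local boundary matrix that is independent of $\bF$. Substituting these matrices in $\Delta L_k$ defines $\Delta_k$.

For (4), equation \eqref{eq:UZ} gives
\[
 L_k^{X/D}\bZ^{X/D}=\sU^{-1}(L_k^XZ^X_+,0),
\]
which proves the displayed equivalence.

It remains to deduce $\Vir(X)$ from $\Vir(X/D)$ when each $D_i$ is nef or satisfies $\Vir(D_i)$. We use the following result of \cite[Sections~2.2 and~2.4]{GWY}. Let $\iota:D_i\to X$ be the inclusion, let $\mathbf s$ be a descendant input on $D_i$, and assume $\Vir(D_i)$. Then
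\begin{equation}\label{eq:GWY}
 (L_k^XZ^X)(\bt+\iota_*\mathbf s)=\operatorname{Cap}(\bG)
\end{equation}
for a state-valued series $\bG$ of the pair $(X,D_i)$ whose $Q^\beta$ coefficient has contact degree $D_i\cdot\beta$. The cap operator has a left inverse, and both are series in effective curve classes.

We show by induction on $\deg\beta$ that the $Q^\beta$ coefficient of $L_k^XZ^X$ vanishes. This is known if $D\cdot\beta\in\NN^r$. Otherwise $D_i\cdot\beta<0$ for some $i$. Then $D_i$ is not nef, so \eqref{eq:GWY} applies. By induction and the left inverse, $\bG$ vanishes in all classes of smaller degree. It also vanishes in class $\beta$, since no relative condition has negative contact degree. Hence the $Q^\beta$ coefficient of \eqref{eq:GWY} is zero. \qed

\begin{rmk}
Assume $\Vir(X/D)$. Let $\mathscr S^0$ be the common kernel of all boundary operators that annihilate $\bZ^{X/D}$. If $\mathsf A$ is such an operator, so is $[L_k^{X/D},\mathsf A]$. Hence $L_k^{X/D}$ preserves $\mathscr S^0$. On this space it equals $L_k^{X/D,\log}+\Delta_k$, so these simpler operators satisfy the Virasoro relations there. Their restrictions to $\mathscr S^0$ are independent of all choices, because two choices differ by a boundary operator that annihilates $\bZ^{X/D}$.
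\end{rmk}

\begin{rmk}\label{rmk:smooth}
Let $D$ be smooth and connected, and assume $\Vir(D)$. Let $\mathscr S$ be the solution space of the rubber insertion equations of \cite{GWY}. Our construction can be applied to their cap operator, as follows.

Let $\sC_+$ and $\sC_-$ be the rows of nonnegative and of negative degree of the cap operator at $\mathbf s=0$. On $\mathscr S$, derivatives in $\mathbf s$ become boundary derivatives. Their reconstruction formula therefore reads $\bF=(\sR_+\sC_++\sR_-\sC_-)\bF$ for local boundary operators $\sR_\pm$. Since $\sC_-$ has no $Q^0$ term, we may take
\[
 \sC=\sC_+,\qquad \sR=(1-\sR_-\sC_-)^{-1}\sR_+ .
\]
The leading diagonal coefficients of $\sC'$ count fibres of the cap through given points of $D$, so they are nonzero.

Their operators preserve $\mathscr S$, and $\sC$ intertwines them with the $L_k^X$. The case $k=-1$ shows that $\Pi$ changes neither $\sC$ on $\mathscr S$ nor $\sR$ on $\sC\mathscr S$. Thus $\sU\bF=(\sC\bF,0)$ for $\bF\in\mathscr S$, and \eqref{eq:def} agrees with their operators on $\mathscr S$.
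\end{rmk}

\section{Examples and applications}\label{sec:examples}

\subsection{The need for boundary derivatives}

The failure of the Virasoro relations found in \cite[Section~3.3]{GWY} cannot be repaired by a better choice of matrices. The proof below examines the same second-order term as their computation.

\begin{prop}\label{prop:nogo}
Let $d\ge2$, and let $M_k$, $k\ge-1$, be boundary matrices with $M_{-1}=0$. Suppose that the operators $L_k^{X/D,\log}+M_k$ satisfy the Virasoro relations on all state-valued series. Then $M_k=\delta_{k,0}(\varepsilon^X-\varepsilon^{X/D,\log})$.
\end{prop}

\begin{proof}
The operators $L'_k=L_k^{X/D,\log}+\delta_{k,0}(\varepsilon^X-\varepsilon^{X/D,\log})$ satisfy the Virasoro relations \cite[Section~1.3]{GWY}. Write the given operators as $L'_k+M'_k$. Then
\begin{equation}\label{eq:MC}
 [L_k',M_l']-[L_l',M_k']+[M'_k,M'_l]=(k-l)M'_{k+l}.
\end{equation}
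Take $k>\max(l,0)$. The only second-order term of $L'_k$ that contains $\partial_{k-1,[\mathrm{pt}]}$ is
\[
 -\hbar\prod_{j=0}^k\Bigl(\frac{d-1}2+j\Bigr)\,\partial_{0,1}\,\partial_{k-1,[\mathrm{pt}]},
\]
and $L'_l$ has no such term. Comparing the coefficients of $\partial_{k-1,[\mathrm{pt}]}$ in \eqref{eq:MC} gives $\partial M'_l/\partial t^0_0=0$ for every $l$.

The relation for the pair $(-1,k+1)$ now reads $E(M'_{k+1})=-(k+2)M'_k$, where $E=\sum_{m,a}t^a_{m+1}\partial/\partial t^a_m$. So $M'_k$ lies in the image of every power of $E$. But $E$ raises the sum of the descendant indices of a monomial by one. Hence $M_k'=0$.
\end{proof}

For a line in $\PP^2$ we have $\varepsilon^X=-15/48$ and $\varepsilon^{X/D,\log}=-7/48$. Moreover, $L_0^{X/D,\log}Z_\varnothing=0$ by \cite[Section~2.5]{GWY}. Thus $L_0'Z_\varnothing=-\frac16Z_\varnothing\ne0$. For this pair, parts (1), (2) and (4) of Theorem~\ref{thm:main} cannot all hold with boundary matrices as corrections.

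\subsection{Removing descendants}

For curves, Okounkov and Pandharipande \cite{OP} use the relative constraints to remove the descendants of $1$. The same is possible in every even dimension. Choose a decomposition
\[
 H^*(X)=\C\cdot1\oplus H_{\mathrm{int}}\oplus\nu_*H^*(\widetilde D)
\]
compatible with the Hodge decomposition.

\begin{prop}\label{prop:unique}
Suppose that $d$ is even and that $\Vir(X/D)$ holds. Then $\bZ^{X/D}$ is the only solution of \eqref{eq:insertion} and of $L_k^{X/D}\bF=0$, $k\ge-1$, with its restriction to inputs $\bt\in H_{\mathrm{int}}[[\psi]]$.
\end{prop}

\begin{proof}
Let $\mathfrak a^j$ be the space of series that vanish to order at least $j$ along $H_{\mathrm{int}}[[\psi]]$. It suffices to show that a solution $\bF\in\mathfrak a^j$, with $j\ge1$, lies in $\mathfrak a^{j+1}$.

Derivatives along $H_{\mathrm{int}}$ preserve $\mathfrak a^j$. Together with \eqref{eq:insertion}, this shows that all iterated derivatives of $\bF$ along $H^{>0}(X)$ lie in $\mathfrak a^j$. We show by induction on $k\ge-1$ that $\partial_{k+1,1}\bF\in\mathfrak a^j$. In the equation $(L_k^{X/D,\log}+\Delta_k)\bF=0$, the dilaton shift contributes
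\[
 -\prod_{i=0}^k\Bigl(\frac{3-d}2+i\Bigr)\,\partial_{k+1,1}\bF ,
\]
and the coefficient is nonzero because $d$ is even. Two other kinds of terms contain a derivative along $1$. The terms $t^0_m\partial_{m+k,1}\bF$ lie in $\mathfrak a^j$. The terms $\partial_{m,1}\partial_{m',[\mathrm{pt}]}\bF$ have $m<k$. Since $[\mathrm{pt}]$ is supported on $D$, they lie in $\mathfrak a^j$ by \eqref{eq:insertion} and induction.

Thus every first derivative of $\bF$ lies in $\mathfrak a^j$, and so $\bF\in\mathfrak a^{j+1}$.
\end{proof}

We have $H_{\mathrm{int}}=0$ for a toric variety with its toric boundary, and for $\PP^d$ with any nonempty simple normal crossings divisor. For these pairs in even dimension, the equations of Theorem~\ref{thm:main} recover the whole descendant potential from the invariants without ordinary markings.

\end{document}
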